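\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\lev}{lev}
\newcommand{\Dcal}{\mathcal{D}}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}

\title{Oblivious and Online Routing with Unknown Terminals:\\
Congestion Bounds Independent of the Network Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every undirected network on $n$ vertices has an oblivious routing whose congestion is within
$O(\log n)$ of the optimum. If all traffic runs among $k$ terminals that are announced in advance,
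the bound improves to $O(\log k)$. We ask whether a bound polylogarithmic in the number of
requests is possible when the requests may appear anywhere in the network.

We show that it is. For every undirected network with capacities at least $1$ and every $k$, there
is an oblivious routing under which any demand of total size at most $k$ has congestion
$O(\log^4 k)\cdot\max\{\OPT,1\}$. As a consequence, a deterministic polynomial-time online
algorithm routes $k$ splittable requests of size at most $1$ with congestion
$O(\log^4 k)\cdot\OPT+O(1)$, without knowing $k$ or the terminals. The best previous ratio was
$O(\min\{k,\log n\})$, and $\Omega(\log k)$ is a lower bound.

Both results follow from a tree embedding theorem in which the load of each tree edge is
truncated at $k$. Hierarchical decompositions lose a factor of $\log n$ for this objective even on
a path. We avoid the loss by giving each cluster a nearly geodesic spine, along which any number
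of distance scales can be skipped.
\end{abstract}

\section{Introduction}

Routing traffic with low congestion is a basic problem in network optimization, and the routes
must often be chosen before all the traffic is known. An \emph{online} algorithm routes each request
when it arrives. An \emph{oblivious} scheme fixes a route for every pair of vertices before seeing
any request. Aspnes et al.~\cite{AAFPW} gave an $O(\log n)$-competitive online algorithm for
$n$-vertex networks, and R\"acke~\cite{R02,R08} showed that in undirected networks the same ratio
can be achieved obliviously. Both bounds are tight in terms of $n$, already on grids~\cite{BL,MMVW}.

When a large network carries little traffic, one would like the guarantee to depend on the traffic
alone. Moitra~\cite{Moitra} introduced vertex sparsifiers for this purpose, and the ensuing
work~\cite{LM,CLLM,EGKRTT} produced an $O(\log k)$-competitive oblivious routing for any fixed set
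of $k$ terminals. However, that routing is built from the terminal set. It says nothing about the
usual online setting, in which a terminal is discovered only when it sends a request. There, the
only bound we are aware of that is independent of $n$ is the trivial ratio $k$, obtained by routing
each request as if it were alone. This leaves the following question.

\begin{quote}
Can $k$ requests in an undirected network be routed online, or obliviously, with a competitive
ratio polylogarithmic in $k$, when nothing is known about their endpoints?
\end{quote}

We answer the question positively for splittable flows, under the standard assumption that no
request is larger than the smallest capacity.

\paragraph{Routing model.}
A \emph{network} is a connected undirected graph $G=(V,E)$ with capacities $c_e\ge1$. A
\emph{demand} $D$ assigns an amount $D_{st}\ge0$ to each unordered pair of distinct vertices, and
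$\|D\|=\sum_{\{s,t\}}D_{st}$. The \emph{congestion} of a multicommodity flow is the maximum, over
the edges $e$, of the total flow on $e$ divided by $c_e$. We write $\OPT(D)$ for the least
congestion of a flow that routes $D$.

An \emph{oblivious routing} specifies a probability distribution over $s$--$t$ paths for each pair,
and splits $D_{st}$ according to it. In the online problem the network is known, and requests
$(s_i,t_i,d_i)$ with $0<d_i\le1$ arrive one at a time. The algorithm must immediately and
irrevocably send $d_i$ units of flow between $s_i$ and $t_i$.

\paragraph{Tree maps.}
Our routes come from trees that may visit a vertex or an edge many times.

\begin{definition}[Tree map]
A \emph{tree map} into a multigraph $H$ is a finite tree $T$ in which each node is labeled by a
vertex of $H$, and each edge is labeled by an edge of $H$ joining the labels of its ends. In
addition, for each vertex $v$ of $H$, one node $\varphi(v)$ with label $v$ is designated. For an
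edge $f$ of $T$, let $\cut_T(f)$ be the number of edges $uv$ of $H$ such that $f$ lies on the path
in $T$ between $\varphi(u)$ and $\varphi(v)$.
\end{definition}

\subsection{Our Results}

Our main result is an oblivious routing that is good for all small demands at once. All implicit
constants in this paper are absolute.

\begin{theorem}\label{thm:oblivious}
For every network and every integer $k\ge2$, there is an oblivious routing under which every demand
$D$ has congestion
\[
O(\log^4k)\cdot\max\{\OPT(D),\ \|D\|/k\}.
\]
It can be computed in polynomial time.
\end{theorem}

The routing depends on $k$, but an online algorithm can change $k$ as requests arrive.

\begin{theorem}\label{thm:online}
There is a deterministic polynomial-time online algorithm that, on every network and for every
$k\ge2$, routes the first $k$ requests with congestion $O(\log^4k)\cdot\OPT+O(1)$. Here $\OPT$ is
the optimal congestion for these $k$ requests.
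\end{theorem}

The lower bounds on grids~\cite{BL,MMVW} use a number of unit requests polynomial in the size of the
grid. They therefore give $\Omega(\log k)$, so polylogarithmic growth in $k$ is the right order. We
do not determine the exponent, which lies between $1$ and $4$. We also leave open the unsplittable
version, in which each request must use a single path.

Theorem~\ref{thm:oblivious} fails in directed networks, as the following network of Azar et
al.~\cite{ACFKR} shows. Take $k+1$ unit-capacity arcs into a sink, and for each pair of these arcs
a source that can use just those two. In any oblivious routing, some arc receives at least $k/2$
units from the $k$ sources that can use it. These $k$ requests can be routed with congestion $1$.

Both theorems are derived from the following statement about graphs.

\begin{theorem}\label{thm:tree}
For every connected multigraph $H$ with $m$ edges and every $k\ge2$, there is a tree map $T$ into
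$H$ with
\[
\sum_{f\in E(T)}\min\{k,\cut_T(f)\}=O(m\log^4k).
\]
\end{theorem}

Without truncation, the sum is the total stretch of the edges of $H$. This can be
$\Theta(m\log n)$ for the best tree, and the bound $O(m\log n)$ of~\cite{FRT} is what drives
R\"acke's theorem.

\subsection{Our Techniques}

\paragraph{Too many scales.}
A hierarchical decomposition joins every cluster to its parent by a path as long as the cluster's
diameter. On a long strip of constant width, each of the $\log n$ scales then costs $\Omega(m)$.
Truncation does not help, because all the cuts are small. A good tree for the strip instead runs a
single path along it and attaches every vertex nearby. The difficulty is to do this in an arbitrary
graph, where strips of different widths may branch and may be nested to any depth.

\paragraph{Spines.}
We give each cluster a path, called its \emph{spine}, and divide the cluster into parts whose radii
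are proportional to their distance from the spine. Near the spine, many scales are skipped in one
step. Each part is cut out so that the number of edges cut is at most a constant times the size of
a \emph{bundle} of long edge-disjoint paths inside it. Where there are $k$ such paths we cut
nothing, and extend the tree at the truncated price of $k$ per edge.

\paragraph{Highways.}
A shortest path is not always a good spine: it may follow a thin shortcut and miss the bundle. For
each bundle size we therefore select in advance a family of balls, called \emph{highways}, whose
total weight is at most $m$. A spine is a shortest path after the edges in highways are discounted.
We show that, apart from a boundary case, every bundle is paid for in one of two ways. Either it
can be charged to objects that are charged in only $O(\log k)$ scales, or its spine meets highways
of large total weight. A highway that pays for a spine never pays for another.

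\subsection{Other Related Work}

Vertex sparsifiers for a known terminal set were studied
in~\cite{Moitra,LM,CLLM,EGKRTT,Chuzhoy}. Elkin, Filtser and Neiman~\cite{EFN} gave terminal versions
of capacity-preserving tree embeddings, again for terminals given in advance. Approximation ratios
that depend on the size of the optimal cut were obtained for sparsest cut and small set expansion
by Anand, Lee, Li and Saranurak~\cite{ALLS}, building on~\cite{FM}. These results concern finding
one cut offline.

We use several known ideas. The passage from lengths to capacities is due to R\"acke~\cite{R08},
and was formulated abstractly by Andersen and Feige~\cite{AF}. Lemma~\ref{lem:carve} is region
growing~\cite{LR}, with flow values in place of volumes. Partitions whose scale is proportional to
the distance from a fixed set appear in~\cite{LN}, and recursive decompositions along shortest
paths in~\cite{AFGN}. Discounting a path so that later shortest paths follow it is part of the
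petal decomposition~\cite{AN}. Confining a charge to a logarithmic window of scales is a common
device, used for distance embeddings with unknown terminals in~\cite{BFU}.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:routing} derives the routing theorems from
Theorem~\ref{thm:tree}. Section~\ref{sec:bundles} introduces bundles, highways and spines, and
Section~\ref{sec:tree} uses them to prove Theorem~\ref{thm:tree}. The running time is treated in
Appendix~\ref{app:lp}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation and terminology.}
In a connected multigraph $H$, the distance $d(u,v)$ is the number of edges on a shortest path, and
$B(x,r)=\{v:d(x,v)\le r\}$. We write $H[U]$ for the subgraph induced by $U$. A subgraph \emph{lies
in} $U$ if all its vertices belong to $U$. Diameters are measured in $H$ unless stated otherwise.

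\paragraph{Parameters.}
In proving Theorem~\ref{thm:tree} we may assume that $k$ is a power of two. For integers $a\ge0$,
called \emph{levels}, set
\[
\Lambda=\log_2k+1,\qquad \Delta_a=10^a,\qquad r_a=\Lambda\Delta_a .
\]
Let $h$ be the least integer with $10^h\ge160k\Lambda$, so that $h=O(\Lambda)$. A \emph{width} is one
of the $\Lambda$ numbers $1,2,4,\dots,k$.

\begin{observation}\label{obs:cover}
Let $P$ be a path in $H$, and let $A_1,\dots,A_j$ be vertex sets such that each edge of $P$ has both
ends in one of them. In any metric on $V(H)$, the distance between the ends of $P$ is at most the
sum of the diameters of $A_1,\dots,A_j$.
\end{observation}

\begin{proof}
From the current vertex, choose a set containing the next edge and jump to the last vertex of $P$
in that set. No set is chosen twice.
\end{proof}

\section{Using Tree Maps for Routing}\label{sec:routing}

Fix a network $G$ and $k\ge2$, and let $\Dcal=\{D:\OPT(D)\le1,\ \|D\|\le k\}$. A \emph{path system}
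$P$ consists of one simple path $P_{st}$ for each pair of vertices. Define
\[
\load_P(e)=\max_{D\in\Dcal}\ \sum_{\{s,t\}:\,e\in P_{st}}D_{st}.
\]

\begin{lemma}\label{lem:lengths}
There is $\alpha=O(\log^4k)$ such that for all lengths $\ell:E\to\mathbb{R}_{\ge0}$, some path
system $P$ satisfies $\sum_e\ell_e\load_P(e)\le\alpha\sum_e\ell_ec_e$.
\end{lemma}

\begin{proof}
There are finitely many path systems, so by continuity and scaling we may assume that the lengths
are positive integers. Form $H$ by replacing each edge $e$ with $\lceil c_e\rceil$ internally
disjoint paths of $\ell_e$ edges each, called the \emph{copies} of $e$. Since $c_e\ge1$, the graph
$H$ has $m\le2\sum_e\ell_ec_e$ edges. Every $D\in\Dcal$ can be routed in $H$ with at most one unit
on each edge.

Let $T$ be given by Theorem~\ref{thm:tree}. For $s,t\in V$, the labels along the path in $T$ from
$\varphi(s)$ to $\varphi(t)$ form a walk in $H$. This walk contains a simple $s$--$t$ path, which is
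a concatenation of whole copies. Let $P_{st}$ be the corresponding path in $G$.

Fix $D\in\Dcal$. Removing an edge $f$ from $T$ splits $V(H)$, through $\varphi$, into two parts
with $\cut_T(f)$ edges between them. The total demand between the parts is thus at most
$\min\{k,\cut_T(f)\}$. Let $F_e$ be the set of edges of $T$ whose labels belong to copies of $e$.
If $e\in P_{st}$, then the path in $T$ from $\varphi(s)$ to $\varphi(t)$ contains at least $\ell_e$
edges of $F_e$. Hence
\[
\ell_e\sum_{\{s,t\}:\,e\in P_{st}}D_{st}\ \le\ \sum_{f\in F_e}\min\{k,\cut_T(f)\}.
\]
The right side does not depend on $D$, so it bounds $\ell_e\load_P(e)$. The sets $F_e$ are
disjoint, and summing over $e$ completes the proof.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:oblivious}}
Consider the finite zero-sum game in which one player chooses a path system $P$, the other chooses
an edge $e$, and the first pays $\load_P(e)/c_e$. Against a mixed strategy $(y_e)$,
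Lemma~\ref{lem:lengths} with $\ell_e=y_e/c_e$ gives a response that pays at most $\alpha$. By the
minimax theorem, some distribution over path systems has $\mathbb{E}[\load_P(e)]\le\alpha c_e$ for
every $e$.

Route each pair according to the distribution of $P_{st}$. Every demand in $\Dcal$ then has
congestion at most $\alpha$. An arbitrary nonzero demand $D$ belongs to $\Dcal$ after division by
$\max\{\OPT(D),\|D\|/k\}$, which gives the stated bound. Appendix~\ref{app:lp} shows how to compute
such a routing.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:online}}
Let $k_i=2^{2^i}$ for $i\ge0$, and $k_{-1}=0$. Phase $i$ consists of the requests whose indices lie
in $(k_{i-1},k_i]$. Route them by Theorem~\ref{thm:oblivious} with parameter $k_i^2$. Their total
size is at most $k_i$, so the phase contributes congestion $O(16^i)\cdot(\OPT+1/k_i)$. The phase
containing request $k$ has $2^i=O(\log k)$, and $\sum_i16^i/k_i$ converges. Summing over the phases
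proves the bound.
\end{proofof}

\section{Bundles and Highways}\label{sec:bundles}

For the rest of the paper, fix a connected multigraph $H$ with $m$ edges.

\begin{definition}[Bundle]
For a width $w$ and a level $a$, a \emph{$(w,a)$-bundle with center $x$} is a set of $w$
edge-disjoint paths that lie in $B(x,r_a)$, each with ends at distance at least $\Delta_a$. Its
\emph{price} is $w\Delta_a$.
\end{definition}

\subsection{Carving a Cluster}

Call $x\in U$ \emph{heavy} in $U$ at level $a$ if $H[U]$ contains a $(k,a)$-bundle with center $x$.

\begin{lemma}\label{lem:carve}
If $x\in U$ is not heavy in $U$ at level $a$, then there is a set $Y$ with
$x\in Y\subseteq U\cap B(x,r_a)$ for which one of the following holds.
\begin{enumerate}[(1)]
\item No edge joins $Y$ to $U\setminus Y$.
\item For some width $w$, the graph $H[Y]$ contains a $(w,a)$-bundle with center $x$, and at most
$4w$ edges join $Y$ to $U\setminus Y$.
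\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Delta=\Delta_a$. For $0\le i\le\Lambda-1$, let $\lambda_i$ be the size of a minimum cut in
$H[U]$ separating $U\cap B(x,i\Delta)$ from $\{v\in U:d(x,v)\ge(i+1)\Delta\}$. It is zero if the
latter set is empty. Let $Y_i$ be the side of this cut that contains $x$. Then
\[
U\cap B(x,i\Delta)\subseteq Y_i\subseteq U\cap B(x,r_a).
\]
By Menger's theorem, $\lambda_i$ edge-disjoint paths in $H[U]$ join the two separated sets. Stop
each path at its first vertex at distance $(i+1)\Delta$ from $x$. The paths then lie in
$U\cap B(x,(i+1)\Delta)$, and each has ends at distance at least $\Delta$. As $x$ is not heavy,
$\lambda_i<k$ for all $i$.

If $\lambda_0=0$, take $Y=Y_0$. Otherwise, since $\lambda_{\Lambda-1}<k=2^{\Lambda-1}$, there is a
first index $i\le\Lambda-2$ with $\lambda_{i+1}\le2\lambda_i$, and it has $\lambda_i\ge1$. Let $w$
be the largest width not exceeding $\lambda_i$, and take $Y=Y_{i+1}$. This set contains the paths
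found for index $i$, and $\lambda_{i+1}\le2\lambda_i\le4w$.
\end{proof}

\subsection{Selecting Highways}

Fix a width $w$. We define a family of connected subgraphs of $H$, called \emph{$w$-items}. Each has
a level, a toll and a weight. There are two kinds.
\begin{itemize}
\item Every edge of $H$ is an item, with level $-1$, toll $1$ and weight $1$.
\item A \emph{highway} of level $a$ is a subgraph $H[B(x,5r_a)]$ selected by the procedure below. It
has toll $\Delta_a/8$ and weight $w\Delta_a/8$.
\end{itemize}
Every item of level less than $a$ has diameter at most $r_a$.

An item is \emph{present at level $a$} if its level is less than $a$ and it is not contained in any
highway whose level is strictly between its own and $a$. It \emph{expires at level $a$} if it is
present at level $a$ and is contained in a highway of level $a$. An item expires at most once, and
is never present afterwards. For every $a\ge0$, every edge belongs to an item present at level $a$:
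among the items of level less than $a$ that contain the edge, take one of largest level.

A path \emph{uses} an item if they share an edge. Given a set of items, the \emph{toll of a path} on
that set is the sum of the tolls of the members it uses. The \emph{toll of a bundle} is the sum of
the tolls of its paths. A bundle of width $w$ has $w$ paths, and they are edge-disjoint, so
\begin{equation}\label{eq:toll}
\text{its toll on a set of items is at most the total weight of the members it uses.}
\end{equation}

\paragraph{The selection procedure.}
Process the levels $a=0,1,2,\dots$ in order. Call a $(w,a)$-bundle \emph{costly} if its toll on the
items present at level $a$ is at least $w\Delta_a/4$. Pick a maximal family of costly bundles whose
centers are pairwise at distance more than $3r_a$. For each of these centers $x$, make
$H[B(x,5r_a)]$ a highway of level $a$. Nothing is selected once $\Delta_a$ exceeds the diameter of
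$H$.

\begin{lemma}\label{lem:highways}
For every width $w$, the following hold.
\begin{enumerate}[(1)]
\item Every $(w,a)$-bundle has toll less than $w\Delta_a/4$ on the items that are present at level
$a$ and do not expire at level $a$.
\item The total weight of all highways is at most $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bundle that is not costly, (1) is immediate. Consider a costly bundle with center $x'$. Every
item present at level $a$ that it uses lies in $B(x',2r_a)$. By maximality, some picked center $x$
has $d(x,x')\le3r_a$. All these items therefore lie in $B(x,5r_a)$ and expire at level $a$. This
proves (1).

For (2), assign to each highway of level $a$ the items present at level $a$ that its picked bundle
uses. By \eqref{eq:toll}, their total weight is at least $w\Delta_a/4$, which is twice the weight of
the highway. No item is assigned to two highways of level $a$, since their centers would then be
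within distance $3r_a$. No item is assigned at two different levels, since it expires at the first.
The total weight $W$ of the highways thus satisfies $2W\le m+W$.
\end{proof}

\subsection{Choosing a Spine}

The next lemma lists the three ways in which a bundle can be paid for.

\begin{lemma}\label{lem:spine}
Suppose that $H[U]$ contains a $(w,a)$-bundle with center $x$, and let $N=U\cap B(x,2r_a)$. At least
one of the following holds.
\begin{enumerate}[(I)]
\item At least $20k$ edges join $N$ to $V(H)\setminus U$.
\item The $w$-items that lie in $N$ and expire at a level in $[a-h,a]$ have total weight at least
$w\Delta_a/4$.
\item There is a path $Q$ in $H$, starting in $B(x,r_a)$, such that
\begin{enumerate}[(a)]
\item $Q$ has at most $60r_a$ edges;
\item the subpath of $Q$ between any two of its vertices $p,q$ has at most $80\Lambda\cdot d(p,q)$
edges;
\item the $w$-highways that lie in $N$ and meet $Q$ have total weight at least
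$w\Delta_a/(320\Lambda)$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (I) and (II) fail, and let $b=\max\{a-h,0\}$. Consider the items that are present at
level $b$ and used by the bundle. They cover all its edges and lie in $B(x,2r_a)$. Call such an item
\emph{internal} if it lies in $U$, and \emph{exposed} otherwise.

We first bound the toll of the bundle on the internal items. Those that expire at a level in $[b,a]$
contribute less than $w\Delta_a/4$, by \eqref{eq:toll} and the failure of (II). The others are
present at level $a$ and do not expire there, so they contribute less than $w\Delta_a/4$ by
Lemma~\ref{lem:highways}(1). Hence some path $P$ of the bundle has toll less than $\Delta_a/2$ on the
internal items.

An exposed item cannot be an edge. It is therefore a highway of level at most $a-h-1$, and has
diameter at most $r_{a-h}$. It is connected and has vertices both inside and outside $U$, so it
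contains an edge from $N$ to $V(H)\setminus U$. Since (I) fails, the exposed items are covered by
fewer than $20k$ balls of radius $r_{a-h}$. The sum of the diameters of these balls is at most
\[
40k\,r_{a-h}=40k\Lambda\,10^{-h}\Delta_a\le\Delta_a/4 .
\]
(If $a\le h$, there are no exposed items and no balls are needed.)

Let $\mathcal{I}$ be the set of internal highways used by $P$. Give length $1/(80\Lambda)$ to every
edge that belongs to a member of $\mathcal{I}$, and length $1$ to all other edges. The resulting
shortest-path metric $d^*$ satisfies $d/(80\Lambda)\le d^*\le d$. Any two vertices of a highway in
$\mathcal{I}$ of level $j$ are joined, through its center, by a walk of at most $10r_j$ of its
edges. Its $d^*$-diameter is thus at most $10r_j/(80\Lambda)=\Delta_j/8$, which is its toll. By
Observation~\ref{obs:cover}, the ends of $P$ are at $d^*$-distance less than
$\Delta_a/2+\Delta_a/4$.

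Let $Q$ be a $d^*$-shortest path between the ends of $P$. Every edge has length at least
$1/(80\Lambda)$, so $Q$ has at most $80\Lambda\cdot\frac34\Delta_a=60r_a$ edges. The subpath between
$p$ and $q$ has at most $80\Lambda\,d^*(p,q)\le80\Lambda\,d(p,q)$ edges. This gives (a) and (b).

The path $Q$ has at least $\Delta_a$ edges, and fewer than $\frac34\Delta_a$ of them have length
$1$. So more than $\Delta_a/4$ of its edges belong to members of $\mathcal{I}$. For
$I\in\mathcal{I}$, the subpath of $Q$ between its first and last vertex in $I$ has $d^*$-length at
most the toll of $I$. The number of edges of $Q$ in $I$ is therefore at most $80\Lambda$ times that
toll. It follows that the members of $\mathcal{I}$ that meet $Q$ have total toll at least
$\Delta_a/(320\Lambda)$. Multiplying by $w$ gives (c).
\end{proof}

When we apply the lemma, we call $U$ the \emph{host} of the bundle. The \emph{type} of the bundle is
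the first of (I), (II), (III) that holds. Its \emph{spine} is the path $Q$ if its type is (III), and
the single vertex $x$ otherwise. Every spine starts in $B(x,r_a)$ and satisfies (a) and (b).

\section{Constructing the Tree}\label{sec:tree}

In this section we prove Theorem~\ref{thm:tree}.

\subsection{Construction}

We build a laminar family of vertex sets, called \emph{cells}, together with the tree $T$. Each cell
$X$ has a level $\lev(X)$, a center and a spine, and lies within distance $r_{\lev(X)}$ of its
center. It also has two objects that change over time.
\begin{itemize}
\item Its \emph{pool} $U_X$ consists of the vertices of $X$ not yet placed in a child of $X$.
Initially $U_X=X$.
\item Its \emph{skeleton} $S_X$ is a subtree of $T$. Initially it is a new copy of the spine. The
first node of this copy is the \emph{root} of $X$.
\end{itemize}
The distance from a vertex to a skeleton is its distance in $H$ to the nearest label of a skeleton
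node. To \emph{attach} a node to a skeleton means to join it to such a nearest node by a new copy of
a shortest path. If this path has no edges, the two nodes are identified.

We start with the single cell $V(H)$. Its level is any $a_0$ for which $r_{a_0}$ is at least the
diameter of $H$. Its center is arbitrary, and its spine consists of the center alone. We then
perform rounds $a=a_0-1,\dots,0$. In round $a$, every cell $X$ of level greater than $a$ executes
the two steps below. A vertex of $U_X$ is \emph{active} in this round if its distance to $S_X$, as
it is at the start of the round, exceeds $2r_a$.

\paragraph{Step 1: carving.}
While $U_X$ contains an active vertex $x$ that is not heavy in $U_X$ at level $a$, apply
Lemma~\ref{lem:carve} and remove the resulting set $Y$ from $U_X$. The edges between $Y$ and the
remaining pool are \emph{cut in round $a$}. Make $Y$ a child of $X$, with level $a$ and center $x$.

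In case (1) of the lemma, the spine of $Y$ is the vertex $x$. In case (2), we \emph{record} the
bundle with host $Y$, and the spine of $Y$ is the spine of that bundle. Attach the root of $Y$ to
$S_X$. The attaching path is the \emph{connector} of $Y$, and is not part of any skeleton.

\paragraph{Step 2: extending the skeleton.}
All remaining active vertices are heavy in $U_X$. Choose a maximal set of them at pairwise distance
more than $4r_a$. For each chosen $x$, \emph{record} a $(k,a)$-bundle in $H[U_X]$ with center $x$ and
host $U_X$. Make a new copy of its spine and attach the first node to $S_X$. The copy and the
attaching path together form a \emph{branch} of level $a$. At the end of the round, add all these
branches to $S_X$.

\paragraph{Placing the vertices.}
After round $0$, the pools partition $V(H)$. For each cell $X$ and each $v\in U_X$, create the node
$\varphi(v)$ and attach it to $S_X$. We regard $\{v\}$ as a \emph{terminal child} of $X$ of level
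$0$, with root $\varphi(v)$ and with the attaching path as its connector. Terminal children are not
counted as cells.

Every new piece is attached at a single node, so $T$ is a tree map into $H$.

\subsection{Analysis}

Let $\Pi$ be the total price of the recorded bundles. Let $Z$ be the sum of $\Delta_a$ over all edges
cut in Step~1, where $a$ is the round in which the edge is cut. By Lemma~\ref{lem:carve},
\begin{equation}\label{eq:Z}
Z\le4\Pi .
\end{equation}
We bound the cost of $T$ in terms of $\Pi$, and then bound $\Pi$.

\begin{claim}\label{clm:short}
A connector of a child of level $a$ has at most $51r_a$ edges. A branch of level $a$ has at most
$111r_a$ edges.
\end{claim}

\begin{proof}
A new cell of level $a$ lies within distance $2r_a$ of its root's label. After round $a$, every
vertex in the pool of an older cell is within distance $5r_a$ of the skeleton. Indeed, either it was
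not active, or it is within $4r_a$ of a center chosen in Step~2, whose spine starts within $r_a$ of
that center.

So at the start of round $a$, every pool vertex is within $5r_{a+1}=50r_a$ of its skeleton. The
spines created in this round start within $r_a$ of such a vertex and have at most $60r_a$ edges.
Connectors of terminal children have at most $5r_0$ edges.
\end{proof}

\begin{lemma}\label{lem:cost}
$\sum_{f\in E(T)}\min\{k,\cut_T(f)\}=O(\Lambda^2)\cdot(\Pi+m)$.
\end{lemma}

\begin{proof}
In this proof, the spine of a cell means its copy in $T$. Call an edge of $T$ \emph{bought} if it
belongs to a branch. Also, whenever a branch of level $a$ in $S_X$ is attached to a node of the spine
of $X$, call bought all edges of that spine within $28400\Lambda r_a$ steps of the node. A branch of
level $a$ accounts for $O(\Lambda r_a)=O(\Lambda^2\Delta_a)$ bought edges, and its bundle has price
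$k\Delta_a$. The bought edges thus contribute $O(\Lambda^2)\cdot\Pi$ to the sum.

For the remaining edges we drop the truncation. It suffices to sum, over the edges $g=uv$ of $H$,
the number of unbought edges on the path in $T$ from $\varphi(u)$ to $\varphi(v)$. Loops contribute
nothing. Let $X$ be the cell of lowest level containing both $u$ and $v$. Let $Y_u$ and $Y_v$ be its
children, possibly terminal, that contain them, and let $a(g)$ be the larger of their levels. Either
both children are terminal, or $g$ was cut in round $a(g)$. Hence
\begin{equation}\label{eq:levels}
\sum_g\Delta_{a(g)}\le Z+m .
\end{equation}
We show that the path has $O(\Lambda r_{a(g)})=O(\Lambda^2\Delta_{a(g)})$ unbought edges. Together
with \eqref{eq:Z} and \eqref{eq:levels}, this proves the lemma.

Consider first the path from $\varphi(u)$ to the root of $Y_u$. For each cell between $u$ and $Y_u$
in the hierarchy, it uses one connector, parts of branches, and part of the cell's spine. The
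unbought edges in a cell of level $j$ number $O(r_j)$. The levels of nested cells are distinct, so
the total is $O(r_{a(g)})$. The same holds for $v$, and for the connectors of $Y_u$ and $Y_v$.

It remains to count the unbought edges on the spine of $X$. Follow the path in $T$ from the root of
$Y_u$ until it first reaches this spine, at a node $p_u$. The path consists of the connector of $Y_u$
and then parts of branches. A branch is attached only to pieces from earlier rounds, so the levels
of these branches strictly increase, and they are all at least $\lev(Y_u)$. Let $j_u$ be the level
of the last branch used, or $\lev(Y_u)$ if none is used. By Claim~\ref{clm:short}, the path has at
most $(51+111\cdot\frac{10}{9})r_{j_u}\le175r_{j_u}$ edges. So the label of $p_u$ is within distance
$177r_{j_u}$ of $u$.

Define $p_v$ and $j_v$ in the same way, and let $j=\max\{j_u,j_v\}$. Since $u$ and $v$ are adjacent,
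the labels of $p_u$ and $p_v$ are within distance $355r_j$ of each other. By property (b) of spines,
the segment of the spine between $p_u$ and $p_v$ has at most $80\Lambda\cdot355r_j=28400\Lambda r_j$
edges. If $j\le a(g)$, this is $O(\Lambda r_{a(g)})$. If $j>a(g)$, then a branch of level $j$ is
attached at $p_u$ or at $p_v$, and the entire segment is bought.
\end{proof}

To bound $\Pi$ we need two facts about how often an object can be charged. Define the
\emph{territory} of a recorded bundle with level $a$, center $x$ and host $U$ to be
$U\cap B(x,2r_a)$. This is the set $N$ of Lemma~\ref{lem:spine}.

\begin{claim}\label{clm:same}
Recorded bundles of the same level have disjoint territories.
\end{claim}

\begin{proof}
After Step~1 of round $a$, the pools, including those of the new cells, partition $V(H)$. Each host
of level $a$ is one of these pools. Two bundles have the same host only if they are recorded in the
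same execution of Step~2, in which case their centers are more than $4r_a$ apart.
\end{proof}

\begin{claim}\label{clm:later}
If a vertex $z$ belongs to both the territory and the spine of a recorded bundle of level $a$, then
$z$ is not in the territory of any recorded bundle of lower level.
\end{claim}

\begin{proof}
Let $X$ be the cell whose skeleton receives this spine. At the end of round $a$, the pool of $X$ is
the host of the bundle. So $z$ belongs to $U_X$ and is also the label of a node of $S_X$. In any
later round $a'$, every active vertex of $X$ is at distance more than $2r_{a'}$ from $z$. A child
carved in that round lies within $r_{a'}$ of an active vertex, so it does not contain $z$. Thus $z$
remains in $U_X$. A bundle of level $a'$ whose host contains $z$ must then be recorded in Step~2 of
$X$. Its center is active, so its territory does not contain $z$.
\end{proof}

\begin{lemma}\label{lem:price}
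$\Pi=O(\Lambda^2m)$.
\end{lemma}

\begin{proof}
We bound the total price of each type separately.

\emph{Type (I).} The price of such a bundle of level $a$ is at most $k\Delta_a$. Charge
$\Delta_a/20$ to each of the at least $20k$ edges that join its territory to the complement of its
host. Each of these edges was cut in some round $a'\ge a$. By Claim~\ref{clm:same}, an edge is
charged at most twice at each level, once through each end. An edge cut in round $a'$ thus receives
at most $\frac{2}{20}\sum_{a\le a'}\Delta_a\le\Delta_{a'}/9$. By \eqref{eq:Z}, the total price of
this type is at most $Z/9\le\frac49\Pi$.

\emph{Type (II).} Fix a width $w$. The price of a bundle is at most four times the total weight of
the items described in (II), all of which lie in its territory. An item that expires at level $j$
can be charged only at levels $j,\dots,j+h$, and at most once at each of them by
Claim~\ref{clm:same}. The $w$-items have total weight at most $2m$ by Lemma~\ref{lem:highways}(2).
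Over all widths, the total price of this type is at most $8(h+1)\Lambda m$.

\emph{Type (III).} Fix a width $w$. The price of a bundle is at most $320\Lambda$ times the total
weight of the highways that lie in its territory and meet its spine. Such a highway contains a
vertex of both the territory and the spine. By Claims~\ref{clm:same} and~\ref{clm:later}, it lies in
the territory of no other recorded bundle of the same or a lower level. So each highway is charged
at most once. By Lemma~\ref{lem:highways}(2), the total price of this type over all widths is at
most $320\Lambda^2m$.

Altogether, $\Pi\le\frac49\Pi+8(h+1)\Lambda m+320\Lambda^2m$. Since $\Pi$ is finite and
$h=O(\Lambda)$, the lemma follows.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:tree}}
By Lemmas~\ref{lem:cost} and~\ref{lem:price}, the tree map $T$ satisfies
\[
\sum_{f\in E(T)}\min\{k,\cut_T(f)\}=O(\Lambda^4m)=O(m\log^4k). \qedhere
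\]
\end{proofof}

\appendix
\section{Computing the Routing}\label{app:lp}

The construction of Section~\ref{sec:tree} is needed only to prove that a good routing exists. To
find one, we use the linear programming approach of Azar et al.~\cite{ACFKR}. Assume that the
capacities are rational.

For each pair $\{s,t\}$, introduce nonnegative variables on both orientations of every edge,
constrained to form a unit $s$--$t$ flow. Let $f_{st}(e)$ be the sum of the two variables on $e$.
Minimize $\alpha$ subject to
\[
\sum_{\{s,t\}}D_{st}\,f_{st}(e)\le\alpha c_e\qquad\text{for all }e\in E\text{ and }D\in\Dcal .
\]
The set $\Dcal$ is the projection of a polytope of polynomial description size, given by the
multicommodity flow constraints and the inequality $\|D\|\le k$. For a fixed edge $e$, a most
violated constraint can therefore be found by solving a linear program over this polytope. The
ellipsoid method then computes an optimal solution in time polynomial in the size of the network and
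in $\log k$.

By Section~\ref{sec:routing}, the optimal value is $O(\log^4k)$. Decomposing each flow into paths and
discarding its cycles gives the oblivious routing of Theorem~\ref{thm:oblivious}.

\end{document}
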